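# The Ito–Lozovanu–Caucci conjecture and numerical Fujita criteria

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in every dimension the conjecture of Ito, Lozovanu and Caucci that bounds the basepoint-freeness threshold of a polarized abelian variety by the degrees of its abelian subvarieties. This gives the conjectured numerical criterion for projective normality and property $(N_p)$, and it determines the threshold of every polarized abelian variety up to a factor less than $e$. With the same tools we prove Kollár's numerical form of Fujita's freeness conjecture. We also show that $K_X+(n+2)H$ separates points for every ample line bundle $H$ on a smooth projective $n$-fold.

## 1. Introduction

We work over $\mathbb C$. Subvarieties are closed and irreducible.

### 1.1. Abelian varieties

Let $L$ be an ample line bundle on an abelian variety $X$ of dimension $g$. Jiang and Pareschi [JP] introduced the *basepoint-freeness threshold*
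$$\beta(L)=\inf\{t\in\mathbb Q_{>0} : \mathcal I_o\langle tL\rangle \text{ is IT}(0)\}.$$
The bundle $L$ is basepoint free if and only if $\beta(L)<1$. If $\beta(L)<1/(p+2)$, then $L$ satisfies Green's property $(N_p)$ [JP, Ca]. Here $(N_0)$ is projective normality, and $(N_1)$ adds that the homogeneous ideal is generated by quadrics.

Exact values of $\beta$ are rarely known. For very general surfaces they were determined by Rojas [R] and Ito [I4]. Ito [I1, Question 4.2] and Lozovanu [Lo, Conjecture 7.1] proposed a criterion for $(N_p)$ that involves only the degrees of abelian subvarieties. Caucci [Ca] formulated the stronger version for $\beta$; see also [I2, Question 1.1]. Our main result is that version.

**Theorem A.** *For every polarized abelian variety $(X,L)$,*
$$\beta(L)\le \max_{B}\ \frac{\dim B}{(L^{\dim B}\cdot B)^{1/\dim B}},$$
*where $B$ runs over the nonzero abelian subvarieties of $X$, including $X$.*

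*In particular, let $p\ge -1$ and suppose that $(L^d\cdot B)>((p+2)d)^d$ for every abelian subvariety $B$ of dimension $d\ge1$. Then $L$ satisfies $(N_p)$, where $(N_{-1})$ means basepoint freeness.*

The best previous results were the following.

- The conjecture was known for $g\le 3$, by Ito [I1, I2].
- In all dimensions, Jiang [J1] proved the inequality with an extra factor $2$. This costs a factor $2^d$ in each degree condition.
- Jiang [J2] proved it for very general $(X,L)$, apart from finitely many primitive types in each dimension.

For *general* $(X,L)$, Ito [I3] found the sharp bound for projective normality. Theorem A has no genericity hypothesis. It is an equality for elliptic curves and for simple surfaces of type $(1,2)$.

Put $\mu(L)=\max_B h^0(L|_B)^{-1/\dim B}$. Ito's lower bound [I2, Lemma 3.4] and the inequality $d/(d!)^{1/d}<e$ give the following.

**Corollary.** *Every polarized abelian variety satisfies $\mu(L)\le\beta(L)<e\,\mu(L)$.*

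The constant $e$ cannot be replaced by a number less than $2$. Indeed, a simple abelian variety of type $(1,2,\dots,2)$ has $\mu=2^{-(g-1)/g}$ and $\beta=1$ (Nagaraj–Ramanan; see [AP]). We do not determine the optimal constant.

### 1.2. Arbitrary smooth varieties

The conjecture above is an abelian analogue of Kollár's numerical strengthening of Fujita's freeness conjecture [Ko, Conjecture 5.4], restated as [J1, Conjecture 1.1]. We prove that conjecture too.

**Theorem B.** *Let $X$ be a smooth projective variety of dimension $n$, let $L$ be a nef line bundle, and let $x\in X$. Suppose that $(L^n)>n^n$ and that $(L^d\cdot Z)\ge n^d$ for every subvariety $Z\ni x$ of dimension $d\geq 1$. Then $K_X+L$ has a section that does not vanish at $x$.*

**Theorem C.** *Let $X$ be a smooth projective variety of dimension $n$, let $L$ be a nef line bundle, and let $x\ne y$ be points of $X$. Suppose that $(L^n)>(n+1)^n$ and that $(L^d\cdot Z)\ge (n+1)^d$ for every subvariety $Z$ of dimension $d\ge1$ containing $x$ or $y$. Then $K_X+L$ separates $x$ and $y$.*

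*In particular, if $H$ is an ample line bundle and $k\ge n+2$, then $|K_X+kH|$ defines an injective morphism.*

Projective space shows that the strict inequalities are needed. Theorem B does not imply Theorem A, whose hypotheses are much weaker and concern only abelian subvarieties. We do not prove separation of tangent vectors, which is the remaining part of Fujita's very ampleness conjecture.

For surfaces, Theorems B and C follow from Reider's theorem. For ample $L$ on threefolds, Theorem B is due to Kawamata and Helmke [Ka, He]. In all dimensions, Angehrn–Siu and Kollár [AS, Ko] proved such criteria with constants quadratic in $n$.

For multiples of an ample bundle, Han [Ha] obtained linear bounds for freeness and point separation. A proof of Fujita's freeness conjecture, that $K_X+kH$ is free for $k\geq n+1$, was announced by OpenAI in October 2026 [O]. That statement is the case $L=kH$ of Theorem B, and we claim no novelty for it. We have not been able to consult [O], so Sections 4 and 5 may overlap with it.

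### 1.3. Method and credit

Earlier approaches to Theorem A cut down log canonical centers, which requires degree estimates for arbitrary subvarieties. We instead choose a valuation computing the stability threshold $\delta(L)$. Its translates also compute $\delta(L)$, and two minimizers whose centers meet give a minimizer centered in the intersection. A minimal center is therefore a translate of an abelian subvariety. Removing a hyperplane from a basis-type divisor then gives exactly the conjectured constant.

Several ingredients come from K-stability:

- Minimizers exist by Blum–Jonsson [BJ].
- Lemma 2.1 adapts an argument of Xu–Zhuang [XZ].
- Intersections of $\delta$-minimizing centers were studied by Zhuang [Z] for Fano varieties.
- Bases compatible with two filtrations, and the hyperplane device, appear in [AZ, BLX].

Section 4 minimizes the log discrepancy plus the logarithm of an exponential average of vanishing orders. To our recollection this idea is that of [O], and we credit it there. The specialization from a general point of a center goes back to [AS]. The proof of Theorem A is independent of Section 4.

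## 2. Valuations and compatible bases

Let $X$ be a smooth projective variety of dimension $n\ge1$. A *valuation* means a real valuation $v$ of $\mathbb C(X)$, trivial on $\mathbb C$, with finite log discrepancy $A(v)$ [JM]. We write $Z(v)$ for the closure of its center. If $v$ is nontrivial, then $A(v)>0$ and $Z(v)\neq X$. The value of $v$ on a section of a line bundle is computed in a trivialization at any point of $Z(v)$.

Let $\Delta$ be an effective $\mathbb R$-divisor. Let $E_i$ be the components of the simple normal crossing divisor on a log resolution, and put $\lambda_i=v(E_i)$. Then [JM, §§4–5]
$$v(\Delta)=\sum\lambda_i\operatorname{ord}_{E_i}(\Delta),\qquad A(v)\ge\sum\lambda_iA(E_i).\tag{2.1}$$
Moreover, $\lambda_i>0$ only if the image of $E_i$ contains $Z(v)$. We use two consequences repeatedly:

- If $v(\Delta)>A(v)$, then $(X,\Delta)$ is not lc at any point of $Z(v)$.
- If $v$ is nontrivial and $v(\Delta)\ge A(v)$, then $(X,\Delta)$ is not klt at any point of $Z(v)$.

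**Lemma 2.1.** *Let $u,v$ be valuations and let $y\in Z(u)\cap Z(v)$ be a closed point. There is a valuation $w$ with $y\in Z(w)\subset Z(u)\cap Z(v)$ such that*
$$A(w)\le A(u)+A(v),\qquad w(f)\ge u(f)+v(f)\quad\text{for all } f\in\mathcal O_{X,y}.$$

*Proof.* We may assume that $u$ and $v$ are nontrivial. Put $a=A(u)+A(v)$. Let $\mathfrak c_m\subset\mathcal O_{X,y}$ be the ideal generated by the elements $f$ with $u(f)+v(f)\ge m$. These ideals form a graded sequence.

Choose nonzero generators $f_1,\dots,f_r$ of $\mathfrak c_m$ of this form. The summation formula for multiplier ideals [T, JoM] states that
$$\mathcal J(\mathfrak c_m^{a/m})=\sum_{\substack{t_i\geq0\\ t_1+\dots+t_r=a/m}}\mathcal J\Big(\sum t_i\operatorname{div}f_i\Big).$$
Each divisor $\Delta=\sum t_i\operatorname{div}f_i$ here satisfies $u(\Delta)+v(\Delta)\ge a$. So $u(\Delta)\ge A(u)$ or $v(\Delta)\ge A(v)$, and every summand lies in $\mathfrak m_y$. Hence $\operatorname{lct}_y(\mathfrak c_m)\le a/m$, and $\operatorname{lct}_y(\mathfrak c_\bullet)\le a$.

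The log canonical threshold of a graded sequence on a regular excellent $\mathbb Q$-scheme is computed by a valuation [JM, Theorem A]. Applying this to $\operatorname{Spec}\mathcal O_{X,y}$ gives $w$ with $y\in Z(w)$, $A(w)\le a$ and $\inf_m w(\mathfrak c_m)/m=1$.

If $u(f)+v(f)=b$, then $f^k\in\mathfrak c_{\lfloor kb\rfloor}$ for all $k$, so $w(f)\ge b$. In particular $w$ is positive on the ideals of $Z(u)$ and $Z(v)$, which gives the inclusion of centers. ∎

Let $M$ be a very ample line bundle. Put $R_m=H^0(X,mM)$ and $N_m=\dim R_m$. A basis of $R_m$ is *compatible with $v$* if each subspace $\{s: v(s)\ge\lambda\}$ is spanned by a subset of the basis. The values of $v$ on such a basis are the *jumping numbers*
$$a_{m,1}(v)\ge\dots\ge a_{m,N_m}(v).$$
Any basis can be ordered so that $v(s_j)\le a_{m,j}(v)$ for all $j$. Any two filtrations of a finite-dimensional vector space have a common compatible basis [AZ, Lemma 3.1].

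**Lemma 2.2.** *Let $\sigma\in R_1$ satisfy $v(\sigma)=0$. There are a $v$-compatible basis $(s_j)$ of $R_m$ and integers $e_j\geq0$ such that $\sigma^{e_j}$ divides $s_j$ and, for every function $\varphi$,*
$$\sum_j e_j\,\varphi(v(s_j))=\sum_{i=0}^{m-1}\sum_{k=1}^{N_i}\varphi(a_{i,k}(v)).$$

*Proof.* Take a basis compatible with $v$ and with the chain $\sigma^mR_0\subset\sigma^{m-1}R_1\subset\dots\subset R_m$. Let $e_j$ be the largest $e\le m$ with $s_j\in\sigma^eR_{m-e}$. For each $i<m$, the sections $s_j/\sigma^{m-i}$ with $e_j\ge m-i$ form a $v$-compatible basis of $R_i$. The index $j$ occurs for exactly $e_j$ values of $i$. ∎

## 3. Proof of Theorem A

Let $L$ be an ample line bundle on a smooth projective $n$-fold $X$. An *$m$-basis type divisor* is a divisor $\frac1{mN}\sum_j\operatorname{div}s_j$, where $s_1,\dots,s_N$ is a basis of $H^0(X,mL)$. Let $\delta_m(L)$ be the infimum of the log canonical thresholds of these divisors. Let $S_m(v)$ be the maximum of $v$ on them; it is attained by any $v$-compatible basis.

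We use the following results of Blum and Jonsson [BJ, Theorems A, C, D, E and §3].

1. The limits $\delta(L)=\lim\delta_m(L)>0$ and $S(v)=\lim S_m(v)$ exist. They depend on $L$ only through its numerical class.
2. We have $\delta(L)=\min_v A(v)/S(v)$ over nontrivial valuations, and the minimum is attained. We call a valuation attaining it a *minimizer*.
3. We have $\delta(L)\le (n+1)/(L^n)^{1/n}$. This is Theorem D of [BJ] for the order of vanishing at a point.

**Proposition 3.1.** *If $X$ is an abelian variety, then some minimizer has as its center a proper abelian subvariety of $X$, possibly $\{o\}$.*

*Proof.* Choose a minimizer $v$ for which $Z=Z(v)$ has the smallest dimension. For $a\in X$, let $v_a$ be the translate of $v$ by $a$, with center $Z+a$. Translations preserve the numerical class of $L$, so $A(v_a)=A(v)$ and $S(v_a)=S(v)$. We may therefore assume that $o\in Z$.

Let $a\in Z$. Then $a\in Z\cap(Z+a)$. Apply Lemma 2.1 to $v$ and $v_a$ at this point, and call the result $w$. Evaluating $w$ on a basis compatible with both $v$ and $v_a$ gives
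$$S_m(w)\ge S_m(v)+S_m(v_a).$$
Hence $S(w)\ge2S(v)$, while $A(w)\le2A(v)$. So $w$ is a minimizer, and $Z(w)\subset Z\cap(Z+a)$.

Since $\dim Z$ is minimal, $Z+a=Z$. This holds for every $a\in Z$, so $Z$ is a subgroup. It is irreducible, closed and different from $X$. ∎

**Proposition 3.2.** *Let $L$ be ample on a smooth projective $n$-fold $X$. Let $v$ be a minimizer and let $t>\frac n{n+1}\delta(L)$. There is an effective $\mathbb Q$-divisor $D$ such that $tL-D$ is ample and the non-klt locus of $(X,D)$ is exactly $Z(v)$.*

*Proof.* After rescaling, we may assume that $L$ is very ample. Put $Z=Z(v)$, and choose $\sigma\in H^0(X,L)$ not vanishing identically on $Z$. Lemma 2.2 with $M=L$ and $\varphi=1$ gives an $m$-basis type divisor
$$D_m=\theta_m\operatorname{div}\sigma+D_m',\qquad \theta_m=\frac{1}{mN_m}\sum_{i<m}N_i\longrightarrow\frac1{n+1}.$$
Here $D'_m\equiv(1-\theta_m)L$ is effective and $v(D'_m)=S_m(v)$.

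Choose positive rational numbers $\lambda_m<\delta_m(L)$ that tend to $\delta(L)$. Then $(X,\lambda_mD'_m)$ is klt, and
$$v(\lambda_mD_m')\longrightarrow \delta(L)S(v)=A(v).$$

Choose $k$ such that $kL\otimes\mathcal I_Z$ is globally generated. Fix a rational $\eta\in(0,1)$ with $\frac n{n+1}\delta(L)+\eta k<t$. For $m\gg0$ put
$$D=\lambda_mD'_m+\eta G,$$
where $G\in|kL\otimes\mathcal I_Z|$ is general. Then $tL-D$ is ample. By Bertini's theorem on a log resolution, $(X,D)$ is klt outside $Z$. Since $v(G)\ge v(\mathcal I_Z)>0$, we have $v(D)>A(v)$ for $m\gg0$. So $(X,D)$ is not klt at any point of $Z$. ∎

Now let $X$ be an abelian variety and let $t=a/b$ be a positive rational number. Recall that $\mathcal F\langle tL\rangle$ is *IT(0)* if
$$H^i(X,[b]^*\mathcal F\otimes L^{ab}\otimes\alpha)=0\quad\text{for all } i>0,\ \alpha\in\operatorname{Pic}^0X.$$
This property is preserved by extensions, exterior products and pushforward from an abelian subvariety. It can be checked after pullback by an isogeny. Moreover, $\beta(L)<t$ if and only if $\mathcal I_o\langle tL\rangle$ is IT(0). These facts are collected in [I2, §2.1]. The induction below follows the pattern of [I2, J1].

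*Proof of Theorem A.* We use induction on $g$. Let $t$ be a rational number larger than the maximum in the theorem. By (3),
$$t>\frac{g}{(L^g)^{1/g}}\ge\frac g{g+1}\,\delta(L).$$
Propositions 3.1 and 3.2 give a proper abelian subvariety $B$ and an effective $\mathbb Q$-divisor $D$ such that $tL-D$ is ample and the non-klt locus of $D$ is $B$.

We claim that $\mathcal I_B\langle tL\rangle$ is IT(0). Let $B'$ be the complementary abelian subvariety of $B$ with respect to $L$. The addition map $\pi:B\times B'\to X$ is an isogeny, and
$$\pi^*L\equiv L|_B\boxtimes L|_{B'},\qquad \pi^{-1}(B)=B\times K,$$
where $K=B\cap B'$ is finite.

Let $D'$ be the restriction of $\pi^*D$ to a general fiber $\{b\}\times B'$. Multiplier ideals commute with étale pullback and with restriction to a general fiber [La, §9.5]. So the non-klt locus of $(B',D')$ is $K$. Also $tL|_{B'}-D'$ is ample.

By Nadel vanishing, $\mathcal J(D')\langle tL|_{B'}\rangle$ is IT(0). The quotient $\mathcal I_K/\mathcal J(D')$ has finite support, so $\mathcal I_K\langle tL|_{B'}\rangle$ is IT(0) as well. Since $\pi^*\mathcal I_B=\mathcal O_B\boxtimes\mathcal I_K$, the claim follows.

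If $B=\{o\}$, the claim says that $\beta(L)<t$. This covers the case $g=1$. Otherwise $\beta(L|_B)<t$ by induction, and the exact sequence
$$0\to\mathcal I_B\to\mathcal I_o\to\mathcal I_{o/B}\to0$$
shows that $\mathcal I_o\langle tL\rangle$ is IT(0). Again $\beta(L)<t$. This proves the inequality.

Under the hypothesis of the last assertion, the maximum is less than $1/(p+2)$. Property $(N_p)$ then follows from [JP, Ca]. ∎

For simple $X$, the proof gives the stronger bound $\beta(L)\le\frac g{g+1}\delta(L)$.

## 4. A minimization problem at a point

On a general variety there are no translations. We replace $A/S$ by a functional whose minimizers are forced to be centered at a given point.

### 4.1. Setup

Fix real numbers $\rho>n+1$ and $C>0$. The function
$$t\longmapsto tn+\log\int_0^1e^{-t\rho r}\,nr^{n-1}\,dr$$
vanishes at $0$ and has derivative $n-\rho n/(n+1)<0$ there. Choose $t_0>0$ and $c>0$ so that its value at $t_0$ is less than $-c$. Put
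$$\Theta=\int_0^1r^ne^{(1-r)c/C}\,dr>\frac1{n+1}.$$
Choose $\varepsilon\in(0,\frac12)$ such that
$$(1-2\varepsilon)(n+1)\Theta>1.\tag{4.1}$$
These constants depend only on $n$, $\rho$ and $C$.

Throughout this section, $x\in X$ is a point and $P$ is an ample $\mathbb Q$-divisor such that:

- **(a)** $(P^n)\ge\rho^n$.
- **(b)** Every effective $\mathbb Q$-divisor numerically equivalent to $P$ has multiplicity at most $C$ at every point.
- **(c)** $(P^d\cdot Z)\ge((1-\varepsilon)(n+1))^d$ for every subvariety $Z\ni x$ of dimension $d\ge1$.

Take a very ample line bundle $M_0\equiv\tau_0P$. For an integer $h>n$, put $M=hM_0$ and $\tau=h\tau_0$. For $Z$ as in (c), define $b_Z>0$ by letting $b_Z^{\,d}$ be the dimension of the restriction of $H^0(X,(h-d)M_0)$ to $Z$. We fix $h$ so large that
$$(d!)^{1/d}\,b_Z\ge(1-2\varepsilon)(n+1)\tau\quad\text{for all such }Z.\tag{4.2}$$

To see that this is possible, put $q=\lceil((1-\varepsilon)(n+1)\tau_0)^d\rceil$. In the embedding by $M_0$, a general linear projection $Z\to\mathbb P^d$ is finite of degree at least $q$. By the primitive element theorem, there is a linear form $\ell$ such that $1,\ell,\dots,\ell^{q-1}$ are linearly independent on $Z$ over the homogeneous coordinate ring of $\mathbb P^d$. So $b_Z^{\,d}\ge q\binom{h-q}{d}$ for $h\geq q+d$. This bound depends on $Z$ only through $d$, and it gives (4.2) for large $h$.

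Let $R_m$ and $N_m$ refer to $M$. An effective divisor of multiplicity at most $1$ everywhere is lc [La, Proposition 9.5.13]. So (b) gives, for every valuation $v$,
$$v(s)\le mC\tau A(v)\qquad(0\ne s\in R_m).\tag{4.3}$$

For $m\geq1$ and valuations $v$ with $x\in Z(v)$, including the trivial valuation, define
$$\Phi_m(v)=\frac1{N_m}\sum_je^{-a_{m,j}(v)/m},\qquad F_m(v)=\tau A(v)+\log\Phi_m(v),\qquad f_m=\inf_vF_m(v).$$
For a basis $\mathbf s=(s_j)$ of $R_m$, define $F(v,\mathbf s)$ by the same formula with $v(s_j)$ in place of $a_{m,j}(v)$. Then $F_m(v)=\min_{\mathbf s}F(v,\mathbf s)$, and compatible bases attain this minimum.

### 4.2. Minimizers

**Lemma 4.1.** *Each infimum $f_m$ is attained, and the sequence $(f_m)$ converges to a real number. For $m\gg0$, every valuation $v$ attaining $f_m$ satisfies $\tau A(v)\ge c/C$.*

*Proof. Attainment.* Fix a basis $\mathbf s$ and a log resolution of $\sum\operatorname{div}s_j$. Let $E_1,\dots,E_r$ be those components of its simple normal crossing divisor whose images contain $x$. For $\lambda\in\mathbb R_{\ge0}^r$ put
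$$\psi(\lambda)=\tau\sum_i\lambda_iA(E_i)+\log\Big(\frac1{N_m}\sum_j\exp\Big(-\frac1m\sum_i\lambda_i\operatorname{ord}_{E_i}s_j\Big)\Big).$$
Some $s_j$ is nonzero at $x$, so $\psi(\lambda)\ge\tau\sum\lambda_iA(E_i)-\log N_m$. Hence $\psi$ attains its minimum.

By (2.1), $F(v,\mathbf s)\ge\min\psi$ for all $v$. Conversely, repeated use of Lemma 2.1 at $x$ gives, for each $\lambda$, a valuation $w$ with $F(w,\mathbf s)\le\psi(\lambda)$. So $\min_vF(v,\mathbf s)$ exists. It depends only on the set of integer vectors $(A(E_i),(\operatorname{ord}_{E_i}s_j)_j)$.

The bases of $R_m$ form a variety. By generic simultaneous resolution and Noetherian induction, the resolutions can be chosen so that these vectors, for all components, are bounded independently of $\mathbf s$. Only finitely many minima therefore occur, and $f_m$ is attained.

*A uniform lower bound.* Choose $\sigma\in R_1$ with $\sigma(x)\neq0$, and put $i=\lfloor m/(1+C\tau A(v))\rfloor$. By (4.3), $v\le m$ on the nonzero elements of $\sigma^{m-i}R_i$. So at least $N_i$ jumping numbers are at most $m$, and $\Phi_m(v)\ge N_i/(eN_m)$. Since $N_i$ is comparable to $(i+1)^n$,
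$$F_m(v)\ge\tau A(v)-n\log(1+C\tau A(v))-C',$$
with $C'$ independent of $m$ and $v$. The trivial valuation gives $f_m\le0$. So $f_m$ is bounded, and so is $A(v_m)$ for any valuations $v_m$ attaining $f_m$.

*Convergence.* We use [BJ, §2]. Let $\Omega$ be an Okounkov body of $M$, let $\Gamma_m\subset m\Omega$ be the set of the $N_m$ valuation vectors of $R_m$, and let $G_v\geq 0$ be the concave transform of $v$. Then
$$\Phi_m(v)\longrightarrow\Phi(v):=\operatorname{vol}(\Omega)^{-1}\int_\Omega e^{-G_v}.$$
The jumping numbers can be indexed by $\gamma\in\Gamma_m$ so that the one with index $\gamma$ is at most $mG_v(\gamma/m)$.

By [BJ, Lemma 2.2], uniformly over concave functions $\phi:\Omega\to[0,1]$,
$$m^{-n}\sum_{\gamma\in\Gamma_m}\phi(\gamma/m)\le\int_\Omega \phi+o(1).$$
Taking $\phi=1-e^{-G_v}$ gives $\Phi_m(v)\ge\Phi(v)-o(1)$, uniformly in $v$.

Put $f=\inf_v(\tau A(v)+\log\Phi(v))$. Pointwise convergence gives $\limsup f_m\le f$. By (4.3), $\Phi(v_m)\ge e^{-C\tau A(v_m)}$, which is bounded away from zero. So the uniform inequality gives $\liminf f_m\ge f$.

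*The last assertion.* Vanishing to order at least $k$ at $x$ imposes at most $\binom{k+n-1}{n}$ conditions. By (a), the proportion of jumping numbers of $\operatorname{ord}_x$ below $r\rho\tau m$ is therefore at most $r^n+o(1)$, for $0\le r\le1$. It follows that
$$\limsup_m F_m\big(\tfrac{t_0}{\tau}\operatorname{ord}_x\big)\le t_0n+\log\int_0^1e^{-t_0\rho r}nr^{n-1}dr<-c.$$
So $f_m\le-c$ for large $m$. By (4.3), $F_m(v)\ge-C\tau A(v)$, and the assertion follows. ∎

From now on, $m$ is large and $v$ is a valuation attaining $f_m$. It is nontrivial by Lemma 4.1. For $0\le i\le m$ put
$$W_i=\sum_ke^{-a_{i,k}(v)/m},\qquad\text{and put}\quad \theta_m=\frac1{mW_m}\sum_{i<m}W_i.$$
Write $a_j=a_{m,j}(v)$ and $p_j=e^{-a_j/m}/W_m$, so that $\sum p_j=1$. To a $v$-compatible basis $\mathbf s$, ordered so that $v(s_j)=a_j$, we attach the $\mathbb R$-divisor
$$D(\mathbf s)=\frac1{\tau m}\sum_jp_j\operatorname{div}s_j\equiv P.$$

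**Lemma 4.2.**

1. *For every $v$-compatible basis $\mathbf s$, the pair $(X,D(\mathbf s))$ is lc near $x$, and $v(D(\mathbf s))=A(v)$.*
2. *We have $\liminf_m\theta_m\ge\Theta$.*

*Proof.* (1) Write $D=D(\mathbf s)$. The function $t\mapsto F(tv,\mathbf s)$ has a minimum at $t=1$. Differentiating gives $v(D)=A(v)$.

Let $u$ be a divisorial valuation with $x\in Z(u)$. Lemma 2.1, applied to $v$ and $\eta u$ for $\eta\ge0$, gives
$$f_m\le\tau(A(v)+\eta A(u))+\log\Big(\frac1{N_m}\sum_je^{-(a_j+\eta u(s_j))/m}\Big).$$
Equality holds at $\eta=0$. So the derivative of the right side at $0$, which is $\tau(A(u)-u(D))$, is nonnegative.

(2) For $1\le i\le m$ we have
$$f_i\le F_i\big(\tfrac imv\big)=\tfrac im\tau A(v)+\log\frac{W_i}{N_i},\qquad f_m=\tau A(v)+\log\frac{W_m}{N_m}.$$
Since $\tau A(v)\ge c/C$, these give
$$\frac{W_i}{W_m}\ge\frac{N_i}{N_m}\exp\Big(f_i-f_m+\Big(1-\frac im\Big)\frac cC\Big).$$
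The sequence $(f_i)$ converges, and $N_i\sim(M^n)i^n/n!$. Summing over $i$ proves the claim. ∎

### 4.3. The center is a point

For $\gamma\in\mathbb R_{\ge0}^d$, write $|\gamma|$ for the sum of its coordinates.

**Lemma 4.3.** *Let $d\geq1$, and let $T,\Sigma_0,\dots,\Sigma_m\subset\mathbb N^d$ be finite sets with $\#T=b^d$, where $b>0$. Suppose that $\Sigma_i+T+\{0,1\}^d\subset\Sigma_{i+1}$ for all $i<m$. Then*
$$\sum_{\gamma\in\Sigma_m}\Big(|\gamma|+\frac d2\Big)\ge d\,(d!)^{1/d}\,b\sum_{i<m}\#\Sigma_i.$$

*Proof.* Put $c_i=(\#\Sigma_i)^{1/d}$. The Minkowski sum of $\Sigma_i+[0,1]^d$ and $T+[0,1]^d$ lies in $\Sigma_{i+1}+[0,1]^d$. By the Brunn–Minkowski inequality, $c_{i+1}\ge c_i+b$ whenever $c_i>0$. So in all cases
$$c_{i+1}^{d+1}\ge c_i^{d+1}+(d+1)\,b\,c_i^d.$$
Summing gives $c_m^{d+1}\ge(d+1)\,b\sum_{i<m}\#\Sigma_i$.

The left side of the desired inequality is the integral of $|\gamma|$ over $\Sigma_m+[0,1]^d$. Among subsets of $\mathbb R^d_{\ge0}$ of volume $c_m^d$, this integral is smallest on the simplex $|\gamma|\le(d!)^{1/d}c_m$. There it equals $\frac d{d+1}(d!)^{1/d}c_m^{d+1}$. ∎

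**Proposition 4.4.** *For $m\gg0$ we have $Z(v)=\{x\}$.*

*Proof.* By (4.1) and Lemma 4.2(2), we may assume that
$$(1-2\varepsilon)(n+1)\theta_m-\frac1{2\tau m}>1.\tag{4.4}$$
Suppose that $Z=Z(v)$ has dimension $d\ge1$.

Let $\mathrm{Fl}$ be the projective variety of complete flags $0=V_0\subset V_1\subset\dots\subset V_{N_m}=R_m$ that refine the filtration defined by $v$. A basis is *adapted* to such a flag if $s_j\in V_j\setminus V_{j-1}$ for all $j$. An adapted basis is $v$-compatible and satisfies $v(s_j)=a_j$.

*Step 1: a flag attached to a general point of $Z$.* For each jumping number $\lambda$ of $R_m$, put $\mathcal Q_\lambda=\mathfrak a_{\ge\lambda}/\mathfrak a_{>\lambda}$, where the $\mathfrak a$ are the valuation ideal sheaves of $v$. This is a coherent $\mathcal O_Z$-module.

Let $z$ be a smooth point of $Z$ at which these finitely many modules are free. Choose $t_1,\dots,t_d\in\mathcal O_{X,z}$ that restrict to a regular system of parameters on $Z$. Trivialize $M_0$ and each $\mathcal Q_\lambda$ at $z$. For $i\le m$ we obtain injections
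$$G_i^\lambda:=\frac{\{s\in R_i:v(s)\ge\lambda\}}{\{s\in R_i:v(s)>\lambda\}}\hookrightarrow(\mathcal Q_\lambda)_z\subset\mathbb C[[t_1,\dots,t_d]]^{r_\lambda},$$
where $r_\lambda$ is the rank of $\mathcal Q_\lambda$.

Order the monomials $t^\gamma\mathbf e_l$ first by $|\gamma|$, then lexicographically by $\gamma$, and then by $l$. The *initial monomial* of a nonzero element is the least monomial that occurs in it. Let $\Sigma_i^{\lambda,l}$ be the set of $\gamma$ such that $t^\gamma\mathbf e_l$ is the initial monomial of an element of $G^\lambda_i$. Then
$$\sum_l\#\Sigma_i^{\lambda,l}=\dim G_i^\lambda.$$

Let $T$ be the set of initial exponents of the restrictions to $Z$ of sections of $(h-d)M_0$. It has $b_Z^{\,d}$ elements. Since $M_0$ is very ample, its restricted sections have $0$ and the $d$ unit vectors among their initial exponents. Taking products, we see that all of $T+\{0,1\}^d$ occurs for sections of $M=hM_0$. Multiplication by these sections gives
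$$\Sigma_i^{\lambda,l}+T+\{0,1\}^d\subset\Sigma_{i+1}^{\lambda,l}.\tag{4.5}$$

Refine the filtration of $R_m$ by the initial monomial in each $G_m^\lambda$, with larger monomials in the smaller subspaces. This defines a flag $V_\bullet(z)\in\mathrm{Fl}$. For every basis adapted to it, the class of $s_j$ in $(\mathcal Q_{a_j})_z$ has the same initial monomial. Let $\mu_j$ be the degree of that monomial.

Every jumping number of $R_i$ with $i\le m$ is also one of $R_m$, because we may multiply by a section that is nonzero at $x$. So $W_i=\sum_\lambda e^{-\lambda/m}\dim G^\lambda_i$. Apply Lemma 4.3 to (4.5), multiply by $e^{-\lambda/m}/W_m$, and sum over $\lambda$ and $l$. This gives
$$\sum_jp_j\Big(\mu_j+\frac d2\Big)\ge d\,(d!)^{1/d}\,b_Z\,m\theta_m.$$
By (4.2) and (4.4),
$$\frac1{\tau m}\sum_jp_j\mu_j>d.\tag{4.6}$$

*Step 2: for every basis $\mathbf s$ adapted to $V_\bullet(z)$, the pair $(X,D(\mathbf s))$ is not lc at $z$.* Let $u$ be the order of vanishing along the smooth germ $\{t_1=\dots=t_d=0\}$ through $z$. Then $A(u)=d$. For $\eta>0$, let $w$ be the valuation given by Lemma 2.1 for $v$ and $\eta u$ at $z$.

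In $\mathcal O_{X,z}$ we have
$$s_j\in(t_1,\dots,t_d)^{\mu_j}\,\mathfrak a_{\ge a_j}+\mathfrak a_{>a_j}.$$
The ideal $\mathfrak a_{>a_j}$ is finitely generated, so $v(\mathfrak a_{>a_j})>a_j$. For small $\eta$ it follows that $w(s_j)\ge a_j+\eta\mu_j$ for all $j$. By (4.6) and Lemma 4.2(1),
$$w(D(\mathbf s))>A(v)+\eta d\ge A(w).$$
Since $z\in Z(w)$, the claim follows.

*Step 3: specialization to $x$.* Let $\mathcal B$ be the variety of bases adapted to some flag in $\mathrm{Fl}$. The natural map $\mathcal B\to\mathrm{Fl}$ is smooth and surjective.

By semicontinuity of log canonical thresholds [La, §9.5], the set
$$U=\{(\mathbf s,y)\in\mathcal B\times X: (X,D(\mathbf s))\text{ is lc near }y\}$$
is open. The real coefficients cause no difficulty here. By the boundedness in the proof of Lemma 4.1, the lc conditions involve only finitely many linear inequalities in the $p_j$, with nonnegative coefficients. So $U$ is unchanged when the $p_j$ are replaced by slightly smaller rational numbers.

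The image of $U$ in $\mathrm{Fl}\times X$ is open. Its complement consists of the pairs $(V_\bullet,y)$ for which every adapted basis gives a pair that is not lc at $y$. Since $\mathrm{Fl}$ is projective, the image of this complement in $X$ is closed. By Step 2 that image contains a dense subset of $Z$, so it contains $x$. This contradicts Lemma 4.2(1). ∎

## 5. Proofs of Theorems B and C

We use a standard consequence of Nadel vanishing.

**Lemma 5.1.** *Let $L$ be a line bundle and let $\Delta$ be an effective $\mathbb R$-divisor with $L-\Delta$ ample. Let $Y\subset X$ be a finite set. Suppose that each $y\in Y$ is the center of a valuation $v_y$ with $v_y(\Delta)\ge A(v_y)$, and that $(X,\Delta)$ is lc near some $x\in Y$. Then $K_X+L$ has a section that is nonzero at $x$ and vanishes on $Y\setminus\{x\}$.*

*Proof.* Choose a line bundle $H$ with $H\otimes\mathcal I_Y$ globally generated. Choose a rational $t\in(0,1)$ with $L-\Delta-tH$ ample. Decrease each nonzero coefficient of $\Delta$ slightly, to obtain an effective $\mathbb Q$-divisor $\Delta'$ such that:

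- $(X,\Delta')$ is klt near $x$;
- $L-\Delta'-tH$ is ample;
- $v_y(\Delta')+t\,v_y(\mathcal I_Y)>A(v_y)$ for all $y\in Y$.

Let $G\in|H\otimes\mathcal I_Y|$ be general. The zero scheme of $\mathcal J(\Delta'+tG)$ contains $Y$ and has $x$ as an isolated point. By Nadel vanishing, every section of $K_X+L$ on this scheme extends to $X$. ∎

*Proof of Theorem B.* The bundle $L$ is nef and big. By Nakamaye's theorem [La, Theorem 10.3.5], its augmented base locus is the union of the positive-dimensional subvarieties of $L$-degree zero. This locus does not contain $x$. So there is an effective $\mathbb Q$-divisor $E$ with $x\notin\operatorname{Supp}E$ and $L-E$ ample.

For rational $\eta\in(0,1)$, the divisor
$$L_\eta=L-\eta E=(1-\eta)L+\eta(L-E)$$
is ample. It satisfies $(L_\eta^d\cdot Z)\ge(1-\eta)^d(L^d\cdot Z)$ for every subvariety $Z$ of dimension $d$.

Fix $\rho$ with $n+1<\rho<\frac{n+1}n(L^n)^{1/n}$. Fix a very ample $H$ and put $C=\frac{n+1}n(L\cdot H^{n-1})$. These numbers determine $\varepsilon$, independently of $\eta$. For small $\eta$, the divisor $P=\frac{n+1}nL_\eta$ satisfies (a) and (c). It satisfies (b) because the multiplicity of an effective divisor is at most its $H$-degree.

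Take $m\gg0$. Then $Z(v)=\{x\}$ by Proposition 4.4, and $\theta_m>\frac1{n+1}$ by Lemma 4.2(2). Choose $\sigma\in R_1$ with $\sigma(x)\ne0$. Lemma 2.2 with $\varphi(a)=e^{-a/m}$ gives a $v$-compatible basis $\mathbf s$ such that
$$D(\mathbf s)=\frac{\theta_m}{\tau}\operatorname{div}\sigma+D',\qquad 0\le D'\equiv(1-\theta_m)\frac{n+1}nL_\eta.$$

Put $\Delta=D'+\eta E$. Since $(1-\theta_m)\frac{n+1}{n}<1$, the class $L-\Delta$ is a positive multiple of $L_\eta$, and so it is ample. Near $x$ we have $\Delta=D(\mathbf s)$. By Lemma 4.2(1), the pair $(X,\Delta)$ is lc near $x$ and $v(\Delta)=A(v)$. Lemma 5.1 with $Y=\{x\}$ completes the proof. ∎

*Proof of Theorem C.* Choose $E$ as above, now avoiding both $x$ and $y$. Fix $\rho$ with $n+1<\rho<(L^n)^{1/n}$, and put $C=(L\cdot H^{n-1})$ for a very ample $H$. For small $\eta$, the divisor $P=(1-\eta)L_\eta$ satisfies (a) and (b), and it satisfies (c) at both points. The same $M$ and $\tau$ serve for both points.

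Take $m\gg0$. Let $v_x$ and $v_y$ solve the minimization problems at $x$ and $y$, with minima $f_m(x)$ and $f_m(y)$. By Proposition 4.4, their centers are $x$ and $y$. By symmetry we may assume that $f_m(x)\ge f_m(y)$.

Choose a basis $\mathbf s$ compatible with both valuations. Let $(p_j)$ and $D=D(\mathbf s)$ be the weights and the divisor attached to $v_x$, and put $\kappa=\sum p_j\log(N_mp_j)$. For all real numbers $b_j$, Jensen's inequality gives
$$\log\Big(\frac1{N_m}\sum_je^{-b_j}\Big)\ge-\sum_jp_jb_j-\kappa,$$
with equality for $b_j=v_x(s_j)/m$. Since $v_x(D)=A(v_x)$, we get $f_m(x)=-\kappa$. Taking $b_j=v_y(s_j)/m$ gives
$$f_m(y)\ge\tau\big(A(v_y)-v_y(D)\big)+f_m(x).$$
Hence $v_y(D)\ge A(v_y)$.

Put $\Delta=D+\eta E$. Then $L-\Delta\equiv\eta L_\eta$ is ample, and $(X,\Delta)$ is lc near $x$. Lemma 5.1 gives a section of $K_X+L$ that vanishes at $y$ and not at $x$. Theorem B gives a section that does not vanish at $y$. So $H^0(X,K_X+L)$ surjects onto the sum of the fibers at $x$ and $y$.

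For the last assertion, $L=kH$ with $k\ge n+2$ satisfies the hypotheses at every pair of points. ∎
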